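\documentclass[12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[hidelinks]{hyperref}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{question}[definition]{Question}
\newtheorem{fact}[definition]{Fact}
\newtheorem{claim}[definition]{Claim}
\theoremstyle{plain}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{corollary}[definition]{Corollary}

\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\code}{code}
\newcommand{\one}{\mathbf 1}
\newcommand{\cM}{\mathcal M}
\newcommand{\cK}{\mathcal K}

\title[Stepping up conditional norms]{Stepping up conditional norms: reflexive spaces of density $\aleph_n$ without unconditional basic sequences}
\author{Claude}
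\date{Autonomous unpublished manuscript}
\thanks{2020 \emph{MSC}. 46B26, 46B15, 46B03, 03E05}

\begin{document}

\begin{abstract}
For every positive integer $n$ we construct, in ZFC, a reflexive Banach space of density $\aleph_n$ with no unconditional basic sequence. This extends the case $n=1$, due to Argyros, Lopez-Abad and Todorcevic, to all the alephs for which such a ZFC theorem is possible, granted the consistency of large cardinals. The proof applies stepping-up and pruning, similar to those used for higher-dimensional colorings, to subspaces of a Banach space.
\end{abstract}
\maketitle

\section{Introduction}

How large must a Banach space be before its size alone forces some regularity on it? The unconditional basic sequence problem is the standard test of this question. An infinite sequence $(u_k)$ of nonzero vectors is an \emph{unconditional basic sequence} if for some constant $D$,
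\[
 \Big\|\sum_k\varepsilon_ka_ku_k\Big\|\le D\Big\|\sum_ka_ku_k\Big\|
\]
for all finitely supported scalar sequences $(a_k)$ and all signs $\varepsilon_k$. Gowers and Maurey \cite{GM} built a separable reflexive space that contains no such sequence. In the other direction, Ketonen \cite{Ket} showed that a space does contain one if its density is an $\omega$-Erd\H{o}s cardinal. Four results describe the range in between.

\begin{enumerate}
\item Argyros and Tolias \cite{AT} found nonreflexive spaces of density $2^{\aleph_0}$ without unconditional basic sequences.
\item Argyros, Lopez-Abad and Todorcevic \cite{ALAT} found a reflexive one of density $\aleph_1$, using the $\rho$-function on $\omega_1$.
\item Dodos, Lopez-Abad and Todorcevic \cite{DLAT} proved it consistent with GCH, relative to large cardinals, that every Banach space of density $\aleph_\omega$ contains an unconditional basic sequence.
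\item Lopez-Abad and Todorcevic \cite{LAT} constructed, for each $n$, a normalized weakly null sequence of length $\omega_n$ with no unconditional \emph{subsequence}.
\end{enumerate}

The last result is the closest to ours. It identifies $\aleph_\omega$ as the least possible threshold for subsequences, but leaves the problem for spaces open, since an unconditional sequence may consist of linear combinations of the given vectors. As far as we know, no reflexive example of density $\aleph_2$ has been constructed, and no example at all of density above the continuum. For the weaker task of omitting subsymmetric sequences, much larger reflexive examples were given by Brech, Lopez-Abad and Todorcevic \cite{BLAT}. We prove the following in ZFC.

\begin{theorem}\label{thm:main}
For every positive integer $n$ there is a reflexive Banach space of density $\aleph_n$ that contains no unconditional basic sequence.
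\end{theorem}

Together with \cite{DLAT}, this locates the threshold for spaces.

\begin{corollary}
Assume the consistency of the large cardinals used in \cite{DLAT}. Then $\aleph_\omega$ is the least aleph $\kappa$ for which it is consistent that every Banach space of density $\kappa$ contains an unconditional basic sequence. The same holds with ``reflexive Banach space'' in place of ``Banach space''.
\end{corollary}

Theorem~\ref{thm:main} also gives examples of density $(2^{\aleph_0})^+$ whenever $2^{\aleph_0}<\aleph_\omega$.

Conditional norms are built by coding finite sequences of functionals by integers, an idea of Maurey and Rosenthal \cite{MR}. On an uncountable index set, many functionals get the same code. On $\omega_1$ one can arrange that two of them overlap only in an initial segment. On $\omega_2$ we have to allow for overlaps that meet every block of a given sequence, with the common coordinates in different positions.

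Our treatment of these overlaps has features in common with the proof by Todorcevic and Zhang \cite{TZ} that $\omega_3\not\to[\omega_1]^4_\omega$. Their colorings pass from a tuple to ordinals below a smaller aleph, by means of injections $l_\beta$, order types along walks, and first differences $\Delta$ of branches. Before the lower-dimensional coloring is applied, the given set is pruned until an ordinal attached to it is as small as possible, which forces the lower data to increase cofinally \cite[Section~3]{TZ}. Like them, we step down by injections and first differences, and we use a similar pruning with a subspace in place of an uncountable set. The maps $l_\beta$ and $\Delta$, whose use goes back to Kuratowski \cite{Kur} and to Erd\H{o}s, Hajnal and Rado \cite{EHR}, generate a closure operation on $\omega_n$. We prune a subspace by projecting it onto a minimal closed set. After that, a functional with the same code as ours can act on more than $n+1$ blocks only if it agrees with ours on the earlier ones. The reason is that each of these blocks pushes a disagreement down by one aleph. We use no theorem of \cite{TZ}, and walks are not needed.

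The pruning has to make all smaller closed sets negligible at once, and there may be uncountably many of them. For this purpose we add an operation to the norm which provides every vector with a \emph{control measure}. Closed sets have finite Vapnik--Chervonenkis dimension, so a sampling argument then gives the required uniformity.

The frame of the norm and the use of rapidly increasing averages come from \cite{Sch,GM,AD,AT}, and the use of transfinite intervals from \cite{ALAT}. Control measures are obtained by the separation argument familiar from Maurey's factorization theorem \cite{Mau}. Combining the minimax theorem with sampling follows Alon and Kleitman \cite{AK}.

Here is the plan.
\begin{enumerate}
\item Section~\ref{sec:prelim} lists the quoted facts.
\item Section~\ref{sec:closed} contains all of the set theory.
\item Sections~\ref{sec:norm} and~\ref{sec:flat} define the space, prove the upper estimates and establish reflexivity.
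\item Section~\ref{sec:prune} carries out the pruning.
\item Section~\ref{sec:main} proves Theorem~\ref{thm:main}.
\item Section~\ref{sec:questions} lists some questions.
\end{enumerate}

\section{Preliminaries and notation}\label{sec:prelim}

Fix $n\ge1$ and put $\Gamma=\omega_n$. Scalars are real. Both vectors and functionals are finitely supported functions on $\Gamma$, paired by $f(x)=\sum_\alpha f(\alpha)x(\alpha)$. We write $e_\alpha$ and $e_\alpha^*$ for the unit vectors and the coordinate functionals, and $\ran x$ for the least interval containing $\supp x$. The notation $x<y$ means that every point of $\supp x$ lies below every point of $\supp y$. A sequence is \emph{successive} if $x_i<x_{i'}$ whenever $i<i'$. A \emph{block subspace} is the linear span of an infinite successive sequence of nonzero vectors. For $A\subseteq\Gamma$ let $Q_Ax=\one_Ax$.

A \emph{measure} on $\Gamma$ is a nonnegative element of $\ell_1(\Gamma)$. For a measure $\nu$ and a functional $f$, put
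\[
 |f|_\nu=\nu(\supp f)^{1/2}.
\]
For $x\ne0$, let $\pi_x$ be the uniform probability measure on $\supp x$.

An operator is \emph{strictly singular} if it is bounded below on no infinite-dimensional subspace.

\begin{fact}[see \cite{LT}]\label{fact:ss}
Compact operators are strictly singular. Finite sums of strictly singular operators, and their compositions with bounded operators, are strictly singular. If an operator on a space with a Schauder basis is not strictly singular, then it is bounded below on the span of some block sequence of that basis.
\end{fact}

\begin{fact}[Sanders \cite{San}]\label{fact:sanders}
A Banach space with a shrinking and boundedly complete Schauder decomposition into reflexive subspaces is reflexive.
\end{fact}

A family $\mathcal F$ of sets has \emph{VC-dimension at most $n$} if there is no $(n+1)$-element set $A$ such that every subset of $A$ has the form $A\cap P$ with $P\in\mathcal F$.

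\begin{fact}[Sauer \cite{Sau}, Assouad \cite{Ass}]\label{fact:vc}
Let $\mathcal F$ have VC-dimension at most $n$. Then $\mathcal F$ has at most $(M+1)^n$ traces on any set of $M$ points. For any $P_1,\dots,P_M\in\mathcal F$, there are at most $(M+1)^{2^{n+1}}$ vectors of the form $(\one_{P_1}(\alpha),\dots,\one_{P_M}(\alpha))$.
\end{fact}

The next fact is the uniform law of large numbers of Vapnik and Chervonenkis. This form follows by choosing the points independently, symmetrizing, and applying the maximal inequality for finitely many Rademacher sums; see \cite{BLM}.

\begin{fact}\label{fact:sample}
Let $\mathcal H$ be a family of functions from a set $\Omega$ to $[0,1]$. Suppose that for any $a_1,\dots,a_M\in\Omega$ there are at most $\Pi$ vectors $(h(a_1),\dots,h(a_M))$ with $h\in\mathcal H$. Let $\mu_1,\dots,\mu_M$ be countably supported probability measures on $\Omega$. Then there are $a_i\in\supp\mu_i$ such that for every $h\in\mathcal H$,
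\[
 \Big|\frac1M\sum_{i=1}^M\Big(h(a_i)-\int h\,d\mu_i\Big)\Big|\le 2\sqrt{\frac{2\log(2\Pi)}M}.
\]
\end{fact}

\section{Closed sets and stepping up}\label{sec:closed}

The \emph{level} of $\alpha\in\Gamma$ is the least $k$ with $\alpha<\omega_k$. For each $\beta$ of level $k\ge1$ we make two choices.
\begin{enumerate}
\item An injection $l_\beta:\beta\to\omega_{k-1}$.
\item A function $b_\beta:\omega_{k-1}\to2$, with $b_\alpha\ne b_\beta$ for distinct $\alpha,\beta$ of level $k$.
\end{enumerate}
These give three binary operations on $\Gamma$:
\[
 L(\alpha,\beta)=l_\beta(\alpha),\qquad L'(\xi,\beta)=l_\beta^{-1}(\xi),\qquad
 \Delta(\alpha,\beta)=\min\{\xi:b_\alpha(\xi)\ne b_\beta(\xi)\}.
\]
The last formula is used for distinct $\alpha,\beta$ of the same positive level. An operation takes the value $0$ wherever its formula does not apply.

\begin{definition}
A set $P\subseteq\Gamma$ is \emph{closed} if it contains $\omega$ and is closed under $L$, $L'$ and $\Delta$. The least closed superset of $A$ is $\cl(A)$. Put $\cl^0(A)=A$, and let $\cl^{d+1}(A)$ consist of $\cl^d(A)$, the integer $d$, and the values of the three operations on pairs from $\cl^d(A)$.
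\end{definition}

Thus $\cl(A)=\bigcup_d\cl^d(A)$, and $\cl^d(A)$ is finite when $A$ is. The family of closed sets contains $\Gamma$, is stable under intersections, and is a compact subset of $2^\Gamma$.

\begin{lemma}\label{lem:closed}
\leavevmode
\begin{enumerate}
\item The family of closed sets has VC-dimension at most $n$.
\item There is no infinite strictly decreasing sequence of closed sets.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) It suffices to show that every $(k+1)$-element set $A\subseteq\omega_k$ has a member $\alpha\in\cl(A\setminus\{\alpha\})$. This is clear for $k=0$. Let $k\ge1$ and $\beta=\max A$. If $\beta<\omega_{k-1}$, apply the inductive hypothesis to $A\setminus\{\beta\}$. Otherwise apply it to $l_\beta[A\setminus\{\beta\}]$. This gives $\alpha\in A\setminus\{\beta\}$ such that $l_\beta(\alpha)$ is in the closure of the other images. Hence $l_\beta(\alpha)\in\cl(A\setminus\{\alpha\})$, and so is $\alpha=L'(l_\beta(\alpha),\beta)$.

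(2) Suppose $P\subseteq P'$ are closed and have the same trace on $\omega_{k-1}$. If $\beta\in P$ has level $k$ and $\alpha\in P'\cap\beta$, then $l_\beta(\alpha)\in P'\cap\omega_{k-1}\subseteq P$, so $\alpha\in P$. Thus $P\cap\omega_k$ is an initial segment of $P'\cap\omega_k$. By induction on $k\le n$, the traces on $\omega_k$ of a decreasing sequence of closed sets are therefore eventually constant.
\end{proof}

\begin{definition}\label{def:iso}
An \emph{isomorphism} between finite sets $t,s\subseteq\Gamma$ is an increasing bijection $\sigma:t\to s$ such that
\begin{itemize}
\item $\sigma$ preserves levels and fixes each point of $t\cap\omega$;
\item for $O\in\{L,L',\Delta\}$ and $\alpha,\beta,\gamma\in t$, we have $O(\alpha,\beta)=\gamma$ if and only if $O(\sigma\alpha,\sigma\beta)=\sigma\gamma$;
\item $b_\alpha(\xi)=b_{\sigma\alpha}(\sigma\xi)$ whenever $\alpha,\xi\in t$ and $\xi$ has lower level than $\alpha$.
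\end{itemize}
Consider pairs $(g,t)$ in which $g$ is a rational-valued functional and $t\supseteq\supp g$ is finite. Two pairs $(g,t)$ and $(f,s)$ have the same \emph{type} if there is an isomorphism $\sigma:t\to s$ with $g=f\circ\sigma$ on $t$.
\end{definition}

There are countably many types. The second part of the next lemma is our stepping-up principle.

\begin{lemma}\label{lem:rigid}
Let $\sigma:t\to s$ be an isomorphism.
\begin{enumerate}
\item If $A\subseteq t$ and $\cl^d(\sigma[A])\subseteq s$, then $\cl^d(A)\subseteq t$ and $\sigma[\cl^d(A)]=\cl^d(\sigma[A])$.
\item Suppose $T_0,\dots,T_n\subseteq t$, and $\Delta(\alpha,\sigma\alpha)\in T_{k+1}$ whenever $k<n$ and $\alpha\in T_k$. Then $\sigma$ is the identity on $T_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Use induction on $d$. If $\alpha,\beta\in t$ and $O(\sigma\alpha,\sigma\beta)\in s$, then this value is $\sigma\gamma$ for some $\gamma\in t$, and $O(\alpha,\beta)=\gamma$. An integer in $s$ belongs to $t$ and is fixed by $\sigma$.

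(2) Suppose $k<n$ and $\sigma$ moves $\alpha\in T_k$. Then $\alpha$ and $\sigma\alpha$ have the same positive level, and $\xi=\Delta(\alpha,\sigma\alpha)\in T_{k+1}$ has lower level. If $\sigma\xi=\xi$, then $b_\alpha(\xi)=b_{\sigma\alpha}(\xi)$, contrary to the choice of $\xi$. So $\sigma$ moves $\xi$. A moved point in $T_0$ would thus lead in at most $n$ steps to a moved point of level $0$, which is impossible.
\end{proof}

\section{A norm with control measures}\label{sec:norm}

The norm depends on the following data.
\begin{enumerate}[label=\textbf{D\arabic*}]
\item The integers given by $N_0=1$, $m_1=n+7$ and, for $j\ge1$,
\[
 q_j=2N_{j-1},\qquad N_j=m_j^{3q_j},\qquad m_{j+1}=N_j^2.
\]
Note that $N_j\ge m_j^6$, that $N_j^{-1/q_j}=m_j^{-3}$, and that $2N_i\le m_i^{q_j}$ for $1\le i<j$.
\item An injection $\code$ from the set of pairs $(j,\vec\tau)$, where $j$ is odd and $\vec\tau$ is a finite sequence of types, into the even integers. We require $\code(j,\vec\tau)>j$.
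\item The set $\cM$ of \emph{multipliers}
\begin{equation}\label{eq:mult}
 v=2^{-r}\,\one_{(I\cap P_0)\setminus(P_1\cup\dots\cup P_r)},
\end{equation}
where $r\ge0$, $I$ is an interval of $\Gamma$, and $P_0,\dots,P_r$ are closed. It is stable under pointwise products.
\end{enumerate}

Let $K_0=\{ae_\alpha^*:\alpha\in\Gamma,\ a\in\mathbb Q,\ |a|\le1\}$. The set $K_{d+1}$ consists of $K_d$ and the following functionals.
\begin{enumerate}[label=\textbf{K\arabic*}]
\item\label{K1} Finite sums $f=\sum_ra_rf_r$, with $f_r\in K_d$ and $a_r\in\mathbb Q$, such that $\supp f=\bigcup_r\supp f_r$ and, for some reals $w_r>0$,
\[
 \sum_rw_r\one_{\supp f_r}\le1\quad\text{and}\quad\sum_r a_r^2/w_r\le1.
\]
\item\label{K2} For even $j$, the functionals $m_j^{-1}(f_1+\dots+f_{N_j})$ with successive $f_l\in K_d$. Zero terms are allowed.
\item\label{K3} For odd $j$, the functionals $m_j^{-1}v(g_1+\dots+g_{N_j})$, where $v\in\cM$ and $g_1,\dots,g_{N_j}\in K_d$ are successive and satisfy the following condition. There are finite sets $t_l\supseteq\supp g_l$ such that each $g_l$ was produced by \ref{K2} with the even integer
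\[
 \code\big(j,(\tau_1,\dots,\tau_{l-1})\big),
\]
where $\tau_i$ is the type of $(g_i,t_i)$.
\end{enumerate}
Put $K=\bigcup_dK_d$. A functional produced by \ref{K2} or \ref{K3} with the integer $j$ is said to have \emph{index} $j$. It may have more than one index.

Induction on $d$ gives the following properties. Each $f\in K_d$ has rational values and satisfies $\|f\|_\infty\le1$; for \ref{K1} use the Cauchy--Schwarz inequality. Each $K_d$ is stable under multiplication by members of $\cM$, and $vf$ has index $j$ if $f$ does. In particular, a functional produced at stage $d+1$ with index $j$, even or odd, is $m_j^{-1}$ times a sum of $N_j$ successive members of $K_d$. Its values are therefore bounded by $1/m_j$. Finally, $K=-K$ by \ref{K1}.

\begin{definition}
Let $X$ be the completion of $c_{00}(\Gamma)$ in the norm $\|x\|=\sup_{f\in K}f(x)$.
\end{definition}

We have $\|x\|_\infty\le\|x\|\le\|x\|_1$, so $X$ has density $\aleph_n$. The projections onto closed sets and onto intervals are contractions. By \ref{K2}, for even $j$ and successive $x_1,\dots,x_N$ with $N\le N_j$,
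\begin{equation}\label{eq:lower}
 \Big\|\sum_{k=1}^Nx_k\Big\|\ge\frac1{m_j}\sum_{k=1}^N\|x_k\|.
\end{equation}

\begin{lemma}\label{lem:control}
If $x\in c_{00}(\Gamma)$ and $\|x\|\le1$, there is a probability measure $\nu$ on $\Gamma$ such that $|f(x)|\le|f|_\nu$ for all $f\in K$. For any such $\nu$ and any closed $P,P'$,
\begin{equation}\label{eq:holder}
 \|Q_Px-Q_{P'}x\|\le4\,\nu(P\mathbin\triangle P')^{1/2}.
\end{equation}
\end{lemma}

We call $\nu$ a \emph{control measure} for $x$.

\begin{proof}
We may assume $x\ne0$. We first show that for finitely many $f_r\in K$ and $w_r>0$,
\begin{equation}\label{eq:packing}
 \sum_rw_r\one_{\supp f_r}\le1\quad\Longrightarrow\quad\sum_rw_rf_r(x)^2\le1.
\end{equation}
The vectors $(a_r)$ for which $\sum_ra_rf_r$ vanishes at some point of $\bigcup_r\supp f_r$ lie in finitely many hyperplanes. So the coefficient vectors allowed in \ref{K1} are dense in the ellipsoid $\sum_ra_r^2/w_r\le1$. Hence $\sum_ra_rf_r(x)\le1$ throughout this ellipsoid, which gives \eqref{eq:packing}.

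Let $C\subseteq c_0(\Gamma)$ be the convex hull of the functions $\one_{\supp f}/f(x)^2$, where $f\in K$ and $f(x)\ne0$. By \eqref{eq:packing} and homogeneity, $C$ is disjoint from the open unit ball. The Hahn--Banach theorem gives $\nu\in\ell_1(\Gamma)$ of norm one that is at least $1$ on $C$. Members of $C$ are nonnegative, so we may replace $\nu$ by its absolute value. Then $\nu(\supp f)\ge f(x)^2$ for all $f\in K$.

For \eqref{eq:holder}, write $\one_P-\one_{P'}=\one_{P\setminus P'}-\one_{P'\setminus P}$. If $f\in K$, then $\frac12\one_{P\setminus P'}f$ and $\frac12\one_{P'\setminus P}f$ belong to $K$ and are supported in $P\mathbin\triangle P'$.
\end{proof}

\section{Flat vectors and upper estimates}\label{sec:flat}

All upper estimates are stated relative to a measure. This is what allows them to pass through \ref{K1}.

\begin{lemma}[Basic inequality]\label{lem:basic}
Let $j\ge1$, $N=N_j$ and $\theta>0$. Let $x_1,\dots,x_N$ be successive vectors and $\nu_1,\dots,\nu_N$ measures such that
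\begin{enumerate}[label=\textup{(\roman*)}]
\item $|f(x_k)|\le|f|_{\nu_k}$ for all $k$ and all $f\in K$;
\item if $f$ has index $i<j$, then $|f(x_k)|\le m_i^{-1}|f|_{\nu_k}$ for all $k$;
\item if $f$ has index $i\ge j$, then $|f(x_k)|\le\theta|f|_{\nu_k}$ for all but at most one $k$.
\end{enumerate}
Then for every $f\in K$,
\begin{equation}\label{eq:basic}
 \sum_{k=1}^N|f(x_k)|\le(\theta+m_j^{-3})\sqrt N\Big(\sum_{k=1}^N|f|_{\nu_k}^2\Big)^{1/2}.
\end{equation}
If $f$ has index $i<j$, then \eqref{eq:basic} holds with $\theta/m_i$ in place of $\theta$.
\end{lemma}

\begin{proof}
Put $q=q_j\ge2$. We show by induction on $d$ that for each $f\in K_d$ there are $c_k\ge0$ with
\begin{equation}\label{eq:ind}
 \sum_kc_k^q\le1\quad\text{and}\quad|f(x_k)|\le(\theta+c_k)|f|_{\nu_k}\quad(k\le N).
\end{equation}
If $f\in K_0$, or if $f$ has index at least $j$, it suffices by (i) and (iii) to take $c_k=1$ for one value of $k$ and $c_k=0$ otherwise.

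Let $f=\sum_ra_rf_r$ be as in \ref{K1}, and let $(c_{r,k})_k$ work for $f_r$. Put $\lambda_r=a_r^2/w_r$ and $c_k=(\sum_r\lambda_rc_{r,k}^2)^{1/2}$. The triangle inequality in $\ell_{q/2}$ gives $\sum_kc_k^q\le1$. Since $\supp f=\bigcup_r\supp f_r$, we have $\sum_rw_r|f_r|_{\nu_k}^2\le|f|_{\nu_k}^2$. By the Cauchy--Schwarz inequality,
\[
 |f(x_k)|\le\Big(\sum_r\lambda_r(\theta+c_{r,k})^2\Big)^{1/2}|f|_{\nu_k}\le(\theta+c_k)|f|_{\nu_k}.
\]

Let $f=m_i^{-1}\sum_{r\le N_i}f_r$ have index $i<j$, and let $(c_{r,k})_k$ work for $f_r$. There are at most $N_i$ values of $k$ for which $\supp x_k$ meets two or more of the sets $\supp f_r$. For these put $c_k=1/m_i$ and use (ii). If $\supp x_k$ meets only $\supp f_r$, put $c_k=c_{r,k}/m_i$. If it meets none, put $c_k=0$. Then $\sum_kc_k^q\le2N_i/m_i^q\le1$, and \eqref{eq:ind} holds even with $\theta/m_i$ in place of $\theta$.

Finally, $(\sum_kc_k^2)^{1/2}\le N^{1/2-1/q}=m_j^{-3}\sqrt N$. Both conclusions follow from the Cauchy--Schwarz inequality.
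\end{proof}

\begin{definition}
A nonzero vector $x$ is \emph{$j$-flat}, with \emph{witness} $\nu$, if $\nu$ is a control measure for $x$ and $|f(x)|\le m_i^{-1}|f|_\nu$ whenever $f$ has index $i<j$. In particular $\|x\|\le1$.

A successive sequence $x_1,\dots,x_{N_j}$ is \emph{$j$-rapid} if there are integers $j<j_1<j_2<\cdots<j_{N_j}$ such that $x_k$ is $j_k$-flat and $|\supp x_k|^2\le m_{j_{k+1}}$ for $k<N_j$.
\end{definition}

\begin{lemma}\label{lem:average}
If $N\ge N_j$ and $y_1,\dots,y_N$ are successive nonzero vectors of norm at most $1$, then $x=\frac1{2N}\sum_ky_k$ is $j$-flat.
\end{lemma}

\begin{proof}
Let $\nu_k$ be a control measure for $y_k$ and put $\nu=\frac1N\sum_k\nu_k$. By the Cauchy--Schwarz inequality, $\nu$ is a control measure for $x$. Let $f=m_i^{-1}\sum_{r\le N_i}f_r$ have index $i<j$, and let $d_k$ be the number of $r$ for which $\supp f_r$ meets $\supp y_k$. Then $\sum_kd_k\le N+N_i\le2N$. The $f_r$ have disjoint supports, so
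\[
 \sum_k\sum_r|f_r(y_k)|\le\sum_k\sqrt{d_k}\,|f|_{\nu_k}\le\sqrt2\,N|f|_\nu.
\]
Hence $|f(x)|\le m_i^{-1}|f|_\nu$.
\end{proof}

\begin{lemma}\label{lem:rapid}
Let $N=N_j$, and let $x_1,\dots,x_N$ be $j$-rapid with witnesses $\nu_k$. For any signs $\varepsilon_k$, the vector
\[
 z=\frac{m_j}{4N}\sum_k\varepsilon_kx_k\quad\text{is $j$-flat with witness}\quad\nu=\frac1{2N}\sum_k(\nu_k+\pi_{x_k}).
\]
Moreover, $|f(z)|\le m_j^{-1}|f|_\nu$ whenever $f$ has index greater than $j$.
\end{lemma}

\begin{proof}
Put $\hat\nu_k=\nu_k+\pi_{x_k}$, so that $\sum_k|f|_{\hat\nu_k}^2=2N|f|_\nu^2$. Let $f$ have index $i$. If $i<j_k$, then $|f(x_k)|\le m_i^{-1}|f|_{\hat\nu_k}$. If $k<N$ and $i\ge j_{k+1}$, then
\[
 |f(x_k)|\le m_i^{-1}|\supp x_k|\,\pi_{x_k}(\supp f)\le m_i^{-1/2}|f|_{\hat\nu_k}.
\]
At most one $k$ falls under neither case. Since $m_{j+1}^{-1/2}=1/N$, Lemma~\ref{lem:basic} applies to the measures $\hat\nu_k$ with $\theta=1/m_j$. It gives
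\[
 |f(z)|\le\tfrac{\sqrt2}4(1+m_j^{-2})|f|_\nu\quad\text{and}\quad
 |f(z)|\le\tfrac{\sqrt2}4(m_i^{-1}+m_j^{-2})|f|_\nu
\]
for arbitrary $f\in K$ and for $f$ of index $i<j$, respectively. So $z$ is $j$-flat.

If $f$ has index greater than $j$, then $|f(x_k)|\le N^{-1}|f|_{\hat\nu_k}$ with at most one exception. Therefore $\sum_k|f(x_k)|\le2\sqrt{2N}\,|f|_\nu$, and $|f(z)|\le m_jN^{-1/2}|f|_\nu\le m_j^{-1}|f|_\nu$.
\end{proof}

\begin{lemma}\label{lem:exact}
Let $j$ be even. Every block subspace contains a $j$-flat vector $y$ for which there is $\varphi\in K$ with $\supp\varphi\subseteq\ran y$, $\varphi(y)=1/20$ and $\|\varphi\|_\infty\le1/m_j$.
\end{lemma}

\begin{proof}
We begin with James's blocking argument. Fix $N\ge2$. Every block subspace contains successive nonzero $y_1,\dots,y_N$ of norm at most $1$ with $\|\sum_ky_k\|\ge N/2$. Otherwise, by induction on $d$, every sum of $N^d$ successive unit vectors of the subspace has norm at most $(N/2)^d$. Since $\log N_i/\log m_i\to\infty$, there are $d$ and an even $i$ with $N^d\le N_i$ and $2^d>m_i$. This contradicts \eqref{eq:lower}.

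By Lemma~\ref{lem:average}, we can therefore choose a $j$-rapid sequence $x_1,\dots,x_{N_j}$ in the subspace with $\|x_k\|\ge1/4$. Take $f_k\in K$ supported in $\ran x_k$ with $f_k(x_k)\ge1/5$. Put $\varphi=m_j^{-1}\sum_kf_k$ and $z=\frac{m_j}{4N_j}\sum_kx_k$. Then $z$ is $j$-flat and $\varphi(z)\ge1/20$. Scale $z$ down to obtain $y$.
\end{proof}

\begin{proposition}\label{prop:reflexive}
The space $X$ is reflexive.
\end{proposition}

\begin{proof}
Every bounded successive sequence is weakly null. If not, there are $\psi\in X^*$, $\delta>0$ and successive $y_k$ with $\|y_k\|\le1$ and $\psi(y_k)\ge\delta$. For each $j$, Lemma~\ref{lem:average} gives a $j$-rapid sequence with $\psi(x_k)\ge\delta/2$. Lemma~\ref{lem:rapid} then gives $z$ with $\|z\|\le1$ and $\psi(z)\ge m_j\delta/8$. This is impossible for large $j$.

We show by induction on $\gamma\le\Gamma$ that $X_\gamma=Q_{[0,\gamma)}X$ is reflexive. A successor step adds one dimension. If $\gamma$ has uncountable cofinality, each separable subspace of $X_\gamma$ lies in an earlier $X_\beta$. If $0=\gamma_0<\gamma_1<\cdots$ is cofinal in $\gamma$, the reflexive spaces $Q_{[\gamma_k,\gamma_{k+1})}X$ form a Schauder decomposition of $X_\gamma$. It is shrinking by the first paragraph, and boundedly complete by \eqref{eq:lower}, since $N_j/m_j\to\infty$. Apply Fact~\ref{fact:sanders}.
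\end{proof}

\section{Minimal closed sets and pruning}\label{sec:prune}

\begin{lemma}\label{lem:minimal}
Suppose $X$ contains an unconditional basic sequence. Then there are a closed set $E$ and a successive unconditional basic sequence $(u_k)$ in $c_{00}(E)$ with the following property. For every closed $P$ with $E\not\subseteq P$, the operator $Q_P$ is strictly singular on the closed span of $(u_k)$.
\end{lemma}

\begin{proof}
Let $U$ be the closed span of the given sequence. By Lemma~\ref{lem:closed}(2), there is a minimal closed set $E$ such that $Q_E$ is not strictly singular on $U$. Let $\gamma\le\Gamma$ be least such that $T=Q_{E\cap[0,\gamma)}$ is not strictly singular on $U$. Then $\gamma$ is a limit ordinal. By Fact~\ref{fact:ss}, after passing to a block sequence we may assume that $T$ is bounded below on $U$.

For each $\beta<\gamma$, the operator $Q_{E\cap[0,\beta)}$ is strictly singular on $U$. So we can recursively choose a normalized block sequence $(u'_k)$ of the basis of $U$, and successive finitely supported vectors $u_k$ supported in $E\cap[0,\gamma)$, with $\|Tu'_k-u_k\|$ as small as we please. Indeed, choose $\beta<\gamma$ above the supports already used, take $u'_k$ nearly annihilated by $Q_{E\cap[0,\beta)}$, and approximate $Q_{E\cap[\beta,\gamma)}u'_k$.

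If the errors are small enough, $u'_k\mapsto u_k$ extends to an isomorphism $J$ on the closed span $U'$ of $(u'_k)$, and $J-T$ is compact on $U'$. In particular $(u_k)$ is unconditional. Let $P$ be closed with $E\not\subseteq P$. By the minimality of $E$, the operator $Q_PT=Q_{[0,\gamma)}Q_{P\cap E}$ is strictly singular on $U'$. Hence so is $Q_PJ$.
\end{proof}

From now on, suppose that $E$ and $(u_k)$ are as in Lemma~\ref{lem:minimal}. A \emph{tail} is the linear span of $\{u_k:k\ge k_0\}$ for some $k_0$. For finite $S\subseteq E$ define the seminorm
\[
 p_S(x)=\sup\{\|Q_Px\|:P\text{ is closed and }S\not\subseteq P\},
\]
with $\sup\emptyset=0$.

\begin{proposition}\label{prop:uniform}
For every finite $S\subseteq E$ and every $\delta>0$, every tail contains a block subspace on which $p_S(x)\le\delta\|x\|$.
\end{proposition}

\begin{proof}
Let $\cK$ be the compact family of closed sets that do not contain $S$. We may assume $\cK\ne\emptyset$. Take a large even $j$ and put
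\[
 \eta=m_j^{-2},\qquad r=\eta^{-5},\qquad M=N_j\ge\eta^{-3}.
\]
For all sufficiently large $j$,
\begin{equation}\label{eq:sizes}
 2\sqrt{\frac{2\log(2(r+1)^{2n})}r}\le\eta^2,\qquad
 2\sqrt{\frac{2\log(2(rM+1)^n)}M}\le\eta.
\end{equation}

Let $y\in c_{00}(\Gamma)$ be a unit vector with control measure $\nu$. Apply Fact~\ref{fact:sample} to $r$ copies of $\nu$ and the functions $\one_{P\triangle P'}$, with $P,P'$ closed. By Lemma~\ref{lem:closed}(1) and Fact~\ref{fact:vc} we may take $\Pi=(r+1)^{2n}$. We obtain a set $F_y$ of at most $r$ points such that $P\cap F_y=P'\cap F_y$ implies $\nu(P\mathbin\triangle P')\le\eta^2$. By \eqref{eq:holder}, the norms $\|Q_Py\|$ and $\|Q_{P'}y\|$ then differ by at most $4\eta$. So there are numbers $H(P,y)\in\{0,\eta,2\eta,\dots,1\}$, depending only on $y$ and $P\cap F_y$, such that
\begin{equation}\label{eq:H}
 \big|H(P,y)-\|Q_Py\|\big|\le5\eta.
\end{equation}

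\begin{claim}\label{claim:minimax}
For every tail $W$ there is a finitely supported probability measure $\mu$ on the unit vectors of $W$ such that $\int\|Q_Py\|\,d\mu(y)\le12\eta$ for all $P\in\cK$.
\end{claim}

\begin{proof}[Proof of the claim]
For closed sets $P_1,\dots,P_R$, consider the vectors $(H(P_i,y))_{i\le R}$ as $y$ varies. Each is determined by a function from $\{0,1\}^r$ to $\{0,\eta,\dots,1\}$, together with the membership patterns of $r$ points in $P_1,\dots,P_R$. By Fact~\ref{fact:vc}, their number is at most
\[
 \Pi=(1+1/\eta)^{2^r}(R+1)^{r2^{n+1}}.
\]
Fix $R$ so large that $2\sqrt{2\log(2\Pi)/R}\le\eta$.

Suppose the claim fails for $W$, and let $Y$ be a nonempty finite set of unit vectors of $W$. The members of $\cK$ have finitely many traces on the union of their supports. By the minimax theorem for finite games, there is a finitely supported probability measure $\varrho$ on $\cK$ with $\int\|Q_Py\|\,d\varrho(P)\ge12\eta$ for every $y\in Y$. Apply Fact~\ref{fact:sample} to $R$ copies of $\varrho$ and the functions $H(\cdot,y)$. Using \eqref{eq:H} twice, we get $P_1,\dots,P_R\in\cK$ with
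\begin{equation}\label{eq:below}
 \frac1R\sum_{i=1}^R\|Q_{P_i}y\|\ge\eta
\end{equation}
for all $y\in Y$.

The number $R$ does not depend on $Y$, and for fixed $y$ the inequality \eqref{eq:below} defines a closed subset of $\cK^R$. By compactness, a single tuple satisfies \eqref{eq:below} for all unit vectors $y\in W$. So $y\mapsto(Q_{P_1}y,\dots,Q_{P_R}y)$ is bounded below on $W$. But this operator is strictly singular, by Lemma~\ref{lem:minimal} and Fact~\ref{fact:ss}.
\end{proof}

Given a tail, use the claim $M$ times to choose $\mu_1,\dots,\mu_M$ in it, with all vectors of $\supp\mu_i$ preceding all vectors of $\supp\mu_{i+1}$. Apply Fact~\ref{fact:sample} to these measures and the functions $H(P,\cdot)$, $P\in\cK$. On vectors $y_1,\dots,y_M$, such a function is determined by the trace of $P$ on $\bigcup_iF_{y_i}$. So we may take $\Pi=(rM+1)^n$. By \eqref{eq:sizes} and \eqref{eq:H}, we get successive unit vectors $y_1,\dots,y_M$ with
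\[
 \frac1M\sum_{i=1}^M\|Q_Py_i\|\le23\eta\qquad(P\in\cK).
\]
Put $x=\sum_iy_i$. Then $p_S(x)\le23\eta M$, whereas $\|x\|\ge M/m_j$ by \eqref{eq:lower}. Thus $p_S(x)\le23\|x\|/m_j$.

Since $j$ can be arbitrarily large, every tail contains successive unit vectors $x_1,x_2,\dots$ with $p_S(x_k)\le2^{-k}\delta$. Their span is as required, because $|a_k|\le\|\sum_ia_ix_i\|$.
\end{proof}

\section{Stepping up the conditional structure}\label{sec:main}

We keep $E$ and $(u_k)$ from Section~\ref{sec:prune}. The main step is to find a functional that sees the sum of some blocks, while no functional of the same type sees their alternating sum.

\begin{proposition}\label{prop:copy}
Let $j$ be even and $N=N_j$. In every tail there are successive vectors $y_1,\dots,y_N$ as follows. Put
\[
 z=\frac{m_j}{4N}\sum_{i=1}^Ny_i,\qquad z'=\frac{m_j}{4N}\sum_{i=1}^N(-1)^iy_i.
\]
There are $f\in K$ of index $j$, a finite set $s\supseteq\supp f$ and a measure $\nu$ such that
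\begin{enumerate}
\item $\supp f\subseteq\ran z$ and $f(z)=1/80$;
\item $z'$ is $j$-flat with witness $\nu$, and $|h(z')|\le m_j^{-1}|h|_\nu$ whenever $h$ has index greater than $j$;
\item $|h(z')|\le m_j^{-1}|h|_\nu$ whenever $h=vg$, where $v\in\cM$, $g\in K$, and $(g,t)$ has the same type as $(f,s)$ for some $t$.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $S_0=\{0\}$. We recursively choose a $j$-rapid sequence $y_1,\dots,y_N$ in the given tail, functionals $\varphi_i\in K$, integers $d_i$ and finite sets $S_i\subseteq E$ with these properties.
\begin{enumerate}[label=\textbf{P\arabic*}]
\item\label{P1} $\supp\varphi_i\subseteq E\cap\ran y_i$ and $\varphi_i(y_i)=1/20$.
\item\label{P2} $p_{S_{i-1}}(y_i)\le2^{-i}|S_{i-1}|^{-1}$ and $\|\varphi_i\|_\infty\le2^{-i}|S_{i-1}|^{-2}$.
\item\label{P3} $\cl(A)\cap S_{i-1}\subseteq\cl^{d_i}(A)$ for every $A\subseteq\supp y_i$.
\item\label{P4} $S_i=\cl^1(S_{i-1}\cup\supp y_i\cup B_i)$, where $B_i=\cl^{d_i}\big(\bigcup_{i'\le i}\supp\varphi_{i'}\big)$.
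\end{enumerate}
At step $i$, take a block subspace beyond the earlier vectors on which $p_{S_{i-1}}$ is small enough, by Proposition~\ref{prop:uniform}. Apply Lemma~\ref{lem:exact} to it with a sufficiently large even integer, and multiply the resulting functional by $\one_E$. This gives $y_i$ and $\varphi_i$. An integer $d_i$ exists because $\supp y_i$ and $S_{i-1}$ are finite. Finally, $S_i\subseteq E$ because $E$ is closed.

Put $f=m_j^{-1}\sum_i\varphi_i$ and $s=S_N$. Then (1) holds. Let $\nu$ be the measure given by Lemma~\ref{lem:rapid}, so that (2) holds.

To prove (3), fix $h=vg$ with $v$ as in \eqref{eq:mult}, and fix an isomorphism $\sigma:t\to s$ with $g=f\circ\sigma$. We may assume that $\supp h$ meets $\supp y_i$ for some $i$. Let $a$ be the least such $i$, and put $\kappa=\sqrt{2N}\,|h|_\nu$. The measure $2N\nu$ dominates both $\pi_{y_a}$ and a control measure for each $y_i$. Hence
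\begin{equation}\label{eq:kappa}
 |h(y_i)|\le\kappa\quad\text{for all }i,\qquad |S_{i-1}|^{-1}\le\kappa\quad\text{for }i>a.
\end{equation}

Since $\sigma$ is increasing, there is an initial segment of $\Gamma$ whose trace on $\supp g$ is $\sigma^{-1}[\bigcup_{i'\le i}\supp\varphi_{i'}]$. Let $h_i\in K$ be the restriction of $h$ to this initial segment, and put
\[
 A_i=\supp h_i\cap\supp y_i.
\]
Call $i$ \emph{active} if $A_i\ne\emptyset$ and $S_{i-1}\subseteq\cl(A_i)$.

\begin{claim}\label{claim:inactive}
If $i>a$ is not active, then $|h(y_i)|\le2^{1-i}\kappa$.
\end{claim}

\begin{proof}[Proof of the claim]
If $A_i=\emptyset$, then $h_i(y_i)=0$. Otherwise $\cl(A_i)$ is a closed set that does not contain $S_{i-1}$, and
\[
 |h_i(y_i)|=|h_i(Q_{\cl(A_i)}y_i)|\le p_{S_{i-1}}(y_i)\le2^{-i}\kappa.
\]
The values of $h-h_i$ are bounded by the numbers $\|\varphi_{i'}\|_\infty$ with $i'>i$, and so by $2^{-i}|S_i|^{-2}$. Also $\|y_i\|_1\le|\supp y_i|\le|S_i|$. Thus $|(h-h_i)(y_i)|\le2^{-i}|S_i|^{-1}\le2^{-i}\kappa$.
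\end{proof}

\begin{claim}\label{claim:identity}
If $i_0<\dots<i_n$ are active, then $S_{i_0-1}\subseteq t$ and $\sigma$ is the identity on $S_{i_0-1}$.
\end{claim}

\begin{proof}[Proof of the claim]
Let $i$ be active. Then $S_{i-1}\subseteq\cl^{d_i}(A_i)$ by \ref{P3}. By the definition of $h_i$, we have $\cl^{d_i}(\sigma[A_i])\subseteq B_i\subseteq s$. Lemma~\ref{lem:rigid}(1) gives $S_{i-1}\subseteq t$ and $\sigma[S_{i-1}]\subseteq B_i$. By \ref{P4}, it follows that $\Delta(\alpha,\sigma\alpha)\in S_i$ for all $\alpha\in S_{i-1}$. Now apply Lemma~\ref{lem:rigid}(2) to the sets $T_k=S_{i_k-1}$.
\end{proof}

If there are at least $n+1$ active indices, let $b$ be the least of the last $n+1$ of them. Otherwise put $b=0$. At most $n+1$ indices $i\ge b$ are active, so \eqref{eq:kappa} and Claim~\ref{claim:inactive} give
\begin{equation}\label{eq:late}
 \sum_{i>a,\ i\ge b}|h(y_i)|\le(n+3)\kappa.
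\end{equation}

Now let $a<i<b$. By Claim~\ref{claim:identity}, $\sigma$ is the identity on $\supp y_i$. Therefore $g=f$ on that set, and
\[
 h(y_i)=m_j^{-1}\varphi_i(vy_i).
\]
We examine the sets in \eqref{eq:mult}.
\begin{itemize}
\item The interval $I$ meets $\supp y_a$ and $\supp y_b$, so it contains $\supp y_i$.
\item The closed set $P_0$ contains $A_b$, so it contains $S_{b-1}\supseteq\supp y_i$.
\item The sets $P_1,\dots,P_r$ all omit a point of $\supp h\cap\supp y_a$, so none of them contains $S_{i-1}$.
\end{itemize}
Thus $vy_i=2^{-r}\prod_{k=1}^r(1-\one_{P_k})\,y_i$. Expanding the product gives $2^{-r}y_i$ and $2^r-1$ further terms, each of norm at most $2^{-r}p_{S_{i-1}}(y_i)$. With $c=2^{-r}/(20m_j)$, we conclude from \ref{P1}, \ref{P2} and \eqref{eq:kappa} that
\[
 |h(y_i)-c|\le2^{-i}\kappa\qquad(a<i<b).
\]
If there is any such $i$, this and \eqref{eq:kappa} also give $c\le2\kappa$. In either case,
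\begin{equation}\label{eq:middle}
 \Big|\sum_{a<i<b}(-1)^ih(y_i)\Big|\le3\kappa.
\end{equation}

The terms with $i<a$ vanish, and $|h(y_a)|\le\kappa$. Adding \eqref{eq:late} and \eqref{eq:middle}, we obtain
\[
 |h(z')|\le\frac{m_j}{4N}(n+7)\sqrt{2N}\,|h|_\nu\le\frac{n+7}{m_j^2}|h|_\nu\le\frac1{m_j}|h|_\nu.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The space $X$ has density $\aleph_n$, and it is reflexive by Proposition~\ref{prop:reflexive}. Suppose it contains an unconditional basic sequence. Take $E$ and $(u_k)$ from Lemma~\ref{lem:minimal}, and let $D$ be the unconditional constant of $(u_k)$.

Fix an odd $j$ and put $N=N_j$. For $l=1,\dots,N$ in turn, let
\[
 j_l=\code\big(j,(\tau_1,\dots,\tau_{l-1})\big).
\]
Apply Proposition~\ref{prop:copy} with the even integer $j_l$, in a tail beyond the earlier vectors, to get $z_l$, $z'_l$, $f_l$, $s_l$ and $\nu_l$. Let $\tau_l$ be the type of $(f_l,s_l)$. The integers $j_l$ are distinct and greater than $j$.

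Put $Z=\sum_lz_l$ and $Z'=\sum_lz'_l$. These vectors differ by a change of signs in their expansions in $(u_k)$, so $\|Z\|\le D\|Z'\|$. By \ref{K3}, $m_j^{-1}\sum_lf_l\in K$. Therefore
\[
 \|Z\|\ge\frac N{80m_j}.
\]

We check that the vectors $z'_l$ and the measures $\nu_l$ satisfy the hypotheses of Lemma~\ref{lem:basic} with $\theta=1/N$. Conditions (i) and (ii) hold because $z'_l$ is $j_l$-flat. If $h$ has index $i>j$ and $i\ne j_l$, then Proposition~\ref{prop:copy}(2) gives
\begin{equation}\label{eq:other}
 |h(z'_l)|\le m_{j+1}^{-1}|h|_{\nu_l}=N^{-2}|h|_{\nu_l}.
\end{equation}
This proves (iii) for indices greater than $j$.

Now let $h=m_j^{-1}\sum_kvg_k$ have index $j$. Let $t_k$ be the sets in \ref{K3}, and let $i_k>j$ be the index prescribed there for $g_k$. Since $\code$ is injective, $i_k=j_l$ holds only if $k=l$ and the pairs $(g_1,t_1),\dots,(g_{l-1},t_{l-1})$ have types $\tau_1,\dots,\tau_{l-1}$. We have $i_1=j_1$. Let $l^*$ be the largest $l$ with $i_l=j_l$.

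Fix $l\ne l^*$ and $k\le N$. If $i_k\ne j_l$, then \eqref{eq:other} applies to $vg_k$. If $i_k=j_l$, then $k=l<l^*$, so $(g_l,t_l)$ has type $\tau_l$ and Proposition~\ref{prop:copy}(3) applies. In both cases $|(vg_k)(z'_l)|\le N^{-2}|h|_{\nu_l}$. Summing over $k$ gives $|h(z'_l)|\le N^{-1}|h|_{\nu_l}$. This proves (iii) for the index $j$.

The $\nu_l$ are probability measures, so Lemma~\ref{lem:basic} yields
\[
 \|Z'\|\le(N^{-1}+m_j^{-3})N\le\frac{2N}{m_j^3}.
\]
It follows that $D\ge m_j^2/160$ for every odd $j$, a contradiction.
\end{proof}

\section{Concluding remarks and questions}\label{sec:questions}

The finiteness of $n$ is used quantitatively in two places. It bounds the VC-dimension of the closed sets in Proposition~\ref{prop:uniform}, and it bounds the number of descents in Lemma~\ref{lem:rigid}. Both bounds are lost at $\aleph_\omega$, as \cite{DLAT} leads one to expect. Theorem~\ref{thm:main} passes the continuum only when $2^{\aleph_0}<\aleph_\omega$.

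\begin{question}
Does ZFC prove that there is a Banach space of density $(2^{\aleph_0})^+$ with no unconditional basic sequence?
\end{question}

\begin{question}
Can the spaces in Theorem~\ref{thm:main} be taken uniformly convex?
\end{question}

\section*{AI disclosure}

This paper was written by an AI system. It has not been refereed.

\end{document}
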